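\documentclass{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsfonts, amsthm, amsmath, amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\He{\mathrm{H}}
\def\Pat{\mathcal{P}}
\def\eps{\varepsilon}

\begin{document}

\title{Heffter arrays and difference families: a partition theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group with a bounded number of involutions (for instance, a cyclic group or a group of odd order), and let $J$ be a subgroup of large index. We prove a partition theorem which splits $\lambda$ copies of $G\setminus J$, up to sign, into solutions of prescribed linear systems. As a first application, we show that a $\lambda$-fold Heffter array over $G$ relative to $J$ exists whenever the counting conditions and one parity condition hold; for $\lambda=1$ the array can be taken simple. The same theorem gives relative difference families with any block size. In particular, for every $k\geq 3$ and all large $v$, a cyclic Steiner system $S(2,k,v)$ exists if and only if $v\equiv 1,k \pmod{k(k-1)}$. We also obtain cyclic decompositions of large complete graphs into any given graph, and the exact size of the optimal $(v,k,1)$ optical orthogonal codes of large length.
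\end{abstract}

\maketitle

\section{Introduction}

Archdeacon \cite{A} defined Heffter arrays as a two-dimensional version of Heffter's difference problem \cite{Hef}. We use the general form due to \cite{RelH,SA}, allowing any finite abelian group.

\begin{defi}\label{def:H}
Let $J$ be a proper subgroup of a finite abelian group $G$. A \emph{$\lambda$-fold Heffter array over $G$ relative to $J$}, with parameters $(m,n;s,k)$, is a partially filled $m\times n$ array with entries in $G\setminus J$ such that
\begin{itemize}
\item[(a)] there are $s$ entries in every row and $k$ entries in every column;
\item[(b)] the entries and their negatives together list each element of $G\setminus J$ exactly $\lambda$ times;
\item[(c)] all row sums and all column sums are zero.
\end{itemize}
It is \emph{simple} if the entries of each row and of each column have an ordering with pairwise distinct partial sums. If $G=\Z_v$ and $|J|=t$, the array is denoted by ${}^\lambda\He_t(m,n;s,k)$.
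\end{defi}

As usual, we consider parameters satisfying
\begin{equation}\label{count}
3\leq s\leq n,\qquad 3\leq k\leq m,\qquad 2ms=2nk=\lambda|G\setminus J|.
\end{equation}
Call a list $\Lambda$ a \emph{half-list} if $\Lambda$ and $-\Lambda$ together contain each element of $G\setminus J$ exactly $\lambda$ times, and nothing else. A half-list exists precisely when $\lambda$ is even or $J$ contains all the involutions of $G$. Its sum modulo $2G$ does not depend on the choice of signs. The entries of a Heffter array form a half-list with sum zero, so the following condition is necessary:
\begin{equation}\label{parity}
\text{there is a half-list, and its sum lies in } 2G.
\end{equation}

Most of the literature concerns cyclic groups with $\lambda=t=1$, where Archdeacon conjectured that \eqref{count} is sufficient \cite[Conjecture 6.3]{A}. This was proved for square arrays in \cite{ADDY,CDDY,DW} and for arrays without empty cells in \cite{ABD}. Morini and Pellegrini \cite{MP3} obtained many rectangular arrays from diagonal square ones, and Pellegrini and Traetta \cite{PT} covered a wide further range. For general $\lambda$ and $t$, the known constructions mostly need $s$ and $k$ to be even \cite{MP2}, or $t$ and $\lambda$ to take special values \cite{RelH,SA,Mel,MP3}. We refer to \cite{PD} for a survey, and to \cite{PY} for recent work on simplicity.

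Our first result solves the existence problem for every subgroup of large index. The bound on the index does not depend on $\lambda$, $m$, $n$, $s$ or $k$.

\begin{thm}\label{main}
For every $\tau$ there is an integer $\ell_0$ with the following property. Let $G$ be a finite abelian group with fewer than $\tau$ involutions, let $J$ be a subgroup of index at least $\ell_0$, and assume \eqref{count}. Then a $\lambda$-fold Heffter array over $G$ relative to $J$, with parameters $(m,n;s,k)$, exists if and only if \eqref{parity} holds. If $\lambda=1$, the array can be taken simple.
\end{thm}

For cyclic groups the condition is explicit.

\begin{cor}\label{main_cyc}
There is an absolute constant $\ell_0$ such that, if $v=\ell t$ with $\ell\geq\ell_0$ and \eqref{count} holds with $|G\setminus J|=v-t$, then a ${}^\lambda\He_t(m,n;s,k)$ exists exactly in the following cases:
\begin{itemize}
\item[(1)] $\ell$ and $t$ are odd;
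\item[(2)] $\ell$ is even and $\lambda v\equiv 0\pmod 8$;
\item[(3)] $\ell$ is odd, $t$ is even and $nk\equiv 0\pmod 4$.
\end{itemize}
\end{cor}

So, for each pair $(\lambda,t)$, only finitely many parameter sets are left undecided. For $\lambda=1$, the simple arrays of Theorem \ref{main} yield, by \cite{RelH}, two orthogonal cyclic decompositions of the complete multipartite graph $K_{\ell\times t}$, one into $s$-cycles and one into $k$-cycles. Some hypothesis on the index is needed: if $J$ has index $2$, then $s$ and $k$ must be even. We do not compute $\ell_0$, and we do not treat integer Heffter arrays or the compatible orderings required for biembeddings.

Theorem \ref{main} will be deduced from a general statement on partitions of a group (Theorem \ref{part}). In Section \ref{sec:df} we apply the same statement to Heffter's original problem, with triangles replaced by any graph.

\begin{defi}
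Let $F$ be a simple graph. A \emph{$(G,J,F,\lambda)$-difference family} is a list of copies of $F$ with vertices in $G$ such that the differences $x-y$, taken over all ordered pairs of adjacent vertices, cover each element of $G\setminus J$ exactly $\lambda$ times and no element of $J$.
\end{defi}

For $F=K_k$, these families are the standard source of Steiner systems with a point-regular automorphism group. Peltesohn \cite{Pel} determined the orders of the cyclic Steiner triple systems in 1939, and the case $k=4$ was completed by Zhang, Feng and Wang \cite{ZFW}. For arbitrary $k$, Wilson \cite{Wil} constructed difference families in the additive groups of large finite fields; see \cite{BP} for other graphs. To our knowledge, there was no $k\geq5$ for which the orders of the cyclic systems $S(2,k,v)$ were known up to finitely many exceptions.

\begin{thm}\label{main_df}
Let $F$ be a graph with $e\geq3$ edges and no isolated vertices. For every $\tau$ there is an integer $\ell_0$ with the following property. Let $G$ be a finite abelian group with fewer than $\tau$ involutions, let $J$ be a subgroup of index at least $\ell_0$, and suppose that $\lambda=1$ or $F$ is complete. Then a $(G,J,F,\lambda)$-difference family exists if and only if
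\begin{itemize}
\item[(1)] $2e$ divides $\lambda|G\setminus J|$;
\item[(2)] there is a half-list;
\item[(3)] its sum lies in $2G$, in case all the degrees of $F$ are even.
\end{itemize}
\end{thm}

\begin{cor}\label{steiner}
Let $k\geq3$, let $F$ be as in Theorem \ref{main_df}, and let $v$ be large enough.
\begin{itemize}
\item[(1)] A cyclic $S(2,k,v)$ exists if and only if $v\equiv 1,k\pmod{k(k-1)}$.
\item[(2)] If $v\equiv1\pmod{2e}$, every abelian group of order $v$ acts regularly on the vertices of some decomposition of $K_v$ into copies of $F$.
\end{itemize}
\end{cor}

Finally, a \emph{$(v,k,1)$ optical orthogonal code} \cite{CSW} is a family of $k$-subsets of $\Z_v$ in which no nonzero difference occurs twice.

\begin{thm}\label{ooc}
Let $k\geq3$ and let $v$ be large enough. The maximum size of a $(v,k,1)$ optical orthogonal code is $\left\lfloor\frac{v-1}{k(k-1)}\right\rfloor$, unless $k$ is odd, $v\equiv2\pmod{k(k-1)}$ and $v\equiv4,6\pmod 8$, in which case it is one less.
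\end{thm}

The proofs use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, which M\"uyesser and Pokrovskiy \cite{MuP} applied to zero-sum partitions of groups. From the theory of graph decompositions we borrow the ideas of transformers \cite{BKLO}, of correcting degrees by weights \cite{GKLO}, and of absorbing every subset of a reserved set \cite{DP}. What makes the method work here is that a single local exchange, of two elements for two others with the same sum, is enough to build all the absorbers. The freedom of signs then leaves only a bounded amount of information to be passed from one absorber to the next. Apart from Chernoff's inequality, the external results we need are stated as Theorems \ref{kahn}, \ref{order} and \ref{dense}.

\section{Notation}

We write $[a,b]$ for the set of integers from $a$ to $b$. Throughout, $G$ is an additive abelian group of order $v$ and $G[2]=\{x\in G: 2x=0\}$. We fix $\tau$ and assume $|G/2G|=|G[2]|\leq\tau$. Thus, if $z$ is uniformly distributed on $G$, then $2z$ takes any given value with probability at most $\tau/v$.

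The \emph{label} of a nonzero element $x$ is the set $\pm x=\{x,-x\}$. There are at most $(v+\tau)/2$ labels. For a set $X$ of labels, $\sigma(X)\in G/2G$ is the sum of one representative of each label.

Linear forms $L_1,\ldots,L_j$ in $r$ variables, with integer coefficients, are \emph{independent} if the map $\Z^r\to\Z^j$ that they define is onto. In this case their values at a uniformly random $u\in G^r$ are independent and uniformly distributed.

\begin{defi}\label{def:pat}
A \emph{pattern} $P$ of size $b\geq3$ consists of integer linear forms $L_1,\ldots,L_b$ in $r$ variables, and a finite set of further forms called \emph{guards}, such that
\begin{itemize}
\item[(a)] any two of the $L_i$ are independent;
\item[(b)] any three of the $L_i$ are independent or satisfy a relation with coefficients $\pm1$;
\item[(c)] each guard is independent of each single $L_i$.
\end{itemize}
The pattern is \emph{even} if all the coefficients of $L_1+\dots+L_b$ are even.
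\end{defi}

For $u\in G^r$, put $P(u)=(L_1(u),\ldots,L_b(u))$. We say that $u$ is \emph{proper} if these elements are nonzero and have distinct labels, and no guard vanishes at $u$. The set of these $b$ labels is then a \emph{copy} of $P$. A set of labels is \emph{$P$-tileable} if it is a disjoint union of copies of $P$. Note that $\sigma$ vanishes on every copy of an even pattern.

Unless otherwise stated, constants (including those implied by $O(\cdot)$) depend only on $\tau$ and on the patterns under discussion.

\begin{defi}\label{def:sw}
A pattern $P$ is \emph{switchable} if, for every $\tau$, there are constants $\eta,w>0$ such that the following holds when $v\geq1/\eta$. Let $x,y,x',y'$ be nonzero elements with four distinct labels and $x+y=x'+y'$, and let $Z$ be a set of at most $\eta v$ labels. Then there is a set $W$ of at most $w$ labels, disjoint from $Z$ and from these four labels, such that both
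$$W\cup\{\pm x,\pm y\}\quad\text{and}\quad W\cup\{\pm x',\pm y'\}$$
are $P$-tileable. We call $W$ a \emph{switch} for $(x,y;x',y')$.
\end{defi}

\begin{lem}\label{random}
Let $P$ be a pattern of size $b$, let $Z$ be a set of labels, and choose $u\in G^r$ uniformly. Fix $i\in[1,b]$ and $x\neq0$. Conditionally on $L_i(u)=x$, with probability at least $1-2b|Z|/v-O(1/v)$ the vector $u$ is proper and no $L_j(u)$ with $j\neq i$ has its label in $Z$. Without conditioning, the same bound holds for the probability that $u$ is proper and gives a copy disjoint from $Z$.
\end{lem}

\begin{proof}
Given $L_i(u)=x$, every guard and every $L_j$ with $j\neq i$ is uniformly distributed. So it only remains to bound the probability that $L_h(u)=\pm L_j(u)$, where $h,i,j$ are distinct. If the three forms are independent, it is at most $2/v$. Otherwise $L_h(u)=\theta L_j(u)+\theta' x$ with $\theta,\theta'\in\{1,-1\}$. Then $L_h(u)\neq\theta L_j(u)$, while $L_h(u)=-\theta L_j(u)$ determines $2L_j(u)$ and has probability at most $\tau/v$. The last statement follows by averaging over $x$.
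\end{proof}

\section{The partition theorem}

In this section we show that almost any large set of labels can be partitioned into copies of prescribed patterns, provided that one frequent pattern is switchable.

\begin{thm}\label{part}
Let $\Pat$ be a finite set of patterns, let $P\in\Pat$ be switchable, and let $\alpha>0$. There is $\eps=\eps(\Pat,\alpha,\tau)>0$ with the following property. Let $v\geq1/\eps$ and let $X$ be a set of at least $(1-\eps)v/2$ labels. Let $P_1,\ldots,P_N\in\Pat$ have sizes adding up to $|X|$, with $P_i=P$ for at least $\alpha v$ indices $i$. If $P$ is even, suppose also that every $P_i$ is even and that $\sigma(X)=0$. Then $X$ is a disjoint union $B_1\cup\dots\cup B_N$, where $B_i$ is a copy of $P_i$.
\end{thm}

In the next two lemmas, $P$ is a switchable pattern of size $b$, and tileable means $P$-tileable. A set $T$ of labels is \emph{admissible} if $b$ divides $|T|$ and, in case $P$ is even, $\sigma(T)=0$. Tileable sets are admissible. So are disjoint unions of admissible sets, and differences of nested admissible sets.

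\begin{lem}\label{abs1}
For every $q\geq6$ there are constants $\eta,w>0$, depending also on $q$, such that the following holds when $v\geq1/\eta$. If $T$ is an admissible set of $q$ labels and $|Z|\leq\eta v$, then there is a set $A$ of at most $w$ labels, disjoint from $T\cup Z$, such that both $A$ and $A\cup T$ are tileable.
\end{lem}

\begin{proof}
Using Lemma \ref{random}, choose $q/b$ disjoint copies of $P$ outside $T\cup Z$, one at a time, and call their union $T'$. If $P$ is even, then $\sigma(T')=0=\sigma(T)$. If not, the class of $\sum_iL_i(u)$ in $G/2G$ is uniformly distributed, and takes each value with probability at least $1/\tau$. For small $\eta$ this exceeds the probability of failure in Lemma \ref{random}, so the last copy can be chosen to give $\sigma(T')=\sigma(T)$.

Let $x_1,\ldots,x_q$ and $x'_1,\ldots,x'_q$ represent the labels of $T$ and $T'$, and write $\sum x_i-\sum x'_i=2\delta$. Choose $y_1,\ldots,y_q\in G$ uniformly at random subject to
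$$\sum_{i\text{ odd}}y_i=\delta,\qquad \sum_{i\text{ even}}y_i=\sum_{i=1}^q x_i-\delta,$$
and put $y'_i=(-1)^iy_i$. Then $\sum y_i=\sum x_i$ and $\sum y'_i=\sum x'_i$. Choose $c_0,c'_0\in G$ uniformly and independently, and define
$$c_i=c_{i-1}+x_i-y_i,\qquad c'_i=c'_{i-1}+x'_i-y'_i\qquad (i\in[1,q]).$$
Note that $c_q=c_0$ and $c'_q=c'_0$.

We claim that, with probability $1-O(\eta)$, the $3q$ elements $y_i,c_i,c'_i$ with $i\in[1,q]$ have distinct labels outside $T\cup T'\cup Z$. Each of them is uniformly distributed. Any two of the $y_i$ are independent, because there are at least three indices of each parity. Also, two elements from different sequences are independent. The sum $c_i+c_j$ is $2c_0$ plus a term independent of $c_0$, so it vanishes with probability at most $\tau/v$. Finally, for $1\leq i<j\leq q$, the difference $c_i-c_j$ is a constant plus $y_{i+1}+\dots+y_j$. The interval $[i+1,j]$ either contains an odd index while missing $1$, or is a single even index. In both cases it contains some, but not all, of the indices of one parity, and so $c_i-c_j$ is uniformly distributed. The same applies to the $c'_i$. This proves the claim, and we fix such a choice.

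Now choose, one at a time, switches $W_i$ for $(x_i,c_{i-1};y_i,c_i)$ and $W'_i$ for $(x'_i,c'_{i-1};y'_i,c'_i)$, each avoiding $Z$, $T$ and all the labels chosen before it. Put
$$Y=\{\pm y_1,\ldots,\pm y_q\},\qquad K=\bigcup_{i=1}^q\bigl(W_i\cup\{\pm c_i\}\bigr),\qquad K'=\bigcup_{i=1}^q\bigl(W'_i\cup\{\pm c'_i\}\bigr).$$
Since $c_0=c_q$, the set $K\cup T$ is the disjoint union of the sets $W_i\cup\{\pm x_i,\pm c_{i-1}\}$, and $K\cup Y$ is the disjoint union of the sets $W_i\cup\{\pm y_i,\pm c_i\}$. So both are tileable, and similarly so are $K'\cup T'$ and $K'\cup Y$. Hence
$$A=(K\cup Y)\cup(K'\cup T')\quad\text{and}\quad A\cup T=(K\cup T)\cup(K'\cup Y)\cup T'$$
are tileable.
\end{proof}

We now chain these sets together, so as to absorb an arbitrary subset of a given set at linear cost.

\begin{lem}\label{abs2}
There are constants $\eta,C>0$ such that the following holds when $v\geq1/\eta$. Let $R\neq\varnothing$ and $Z$ be sets of at most $\eta v$ labels. Then there is a set $A$ of at most $C|R|$ labels, disjoint from $R\cup Z$, such that, for every $R'\subseteq R$, if $A\cup R'$ is admissible then it is tileable.
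\end{lem}

\begin{proof}
Write $R=\{r_1,\ldots,r_h\}$. Every coset of $2G$ contains at least $v/(2\tau)-1$ labels. So, for small $\eta$, we can choose disjoint sets $Y_1,\ldots,Y_{h+1}$ outside $R\cup Z$, each consisting of one label from every coset of $2G$ and $b+4$ further labels from $2G$. By taking one label of the first kind and between $5$ and $b+4$ of the second kind, we see that $Y_j$ has a subset of size at least $6$ with any prescribed size modulo $b$ and any prescribed value of $\sigma$.

Put $Y_0=\varnothing$, $E_j=Y_{j-1}\cup\{r_j\}\cup Y_j$ for $j\in[1,h]$, and $E_{h+1}=Y_h\cup Y_{h+1}$. These sets have bounded size. For every $j$ and every admissible $T\subseteq E_j$ with $|T|\geq6$, choose a set $A_{j,T}$ as in Lemma \ref{abs1}, avoiding $R$, $Z$, all the $Y_i$ and the sets chosen before. Only $O(h)$ labels are used in total, so this is possible for small $\eta$. Let $A$ be the union of all the $Y_j$ and all the $A_{j,T}$.

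Suppose that $A\cup R'$ is admissible. As the $A_{j,T}$ are tileable, $R'\cup Y_1\cup\dots\cup Y_{h+1}$ is admissible too. Put $Y'_0=\varnothing$ and, for $j=1,\ldots,h$ in turn, choose $Y'_j\subseteq Y_j$ of size at least $6$ so that
$$T_j=(Y_{j-1}\setminus Y'_{j-1})\cup(R'\cap\{r_j\})\cup Y'_j$$
is admissible. What is left is $T_{h+1}=(Y_h\setminus Y'_h)\cup Y_{h+1}$, which is therefore admissible, and has size at least $6$. Thus $A\cup R'$ is the disjoint union of the tileable sets $A_{j,T_j}\cup T_j$ and of the remaining sets $A_{j,T}$.
\end{proof}

Most labels will be covered by means of the following form of the Frankl--R\"odl--Pippenger theorem.

\begin{thm}[Kahn \cite{Kahn}]\label{kahn}
For every $q$ and every $\gamma>0$ there is $\delta>0$ with the following property. Give nonnegative weights to the edges of a hypergraph whose edges have at most $q$ vertices. Suppose that the edges through any vertex have total weight at most $1$, and that the edges through any two distinct vertices have total weight at most $\delta$. Then there is a matching whose size is at least $1-\gamma$ times the total weight of all the edges.
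\end{thm}

The next lemma provides the weights.

\begin{lem}\label{frac}
For every pattern $P$, of size $b$ say, there is a constant $\eta>0$ such that the following holds when $v\geq1/\eta$. Let $Y$ be a set of at least $(1-\eta)v/2$ labels, none of which is the label of an involution. Then there is a random copy of $P$ inside $Y$ which contains each label of $Y$ with probability exactly $b/|Y|$, and any two given labels with probability at most $8b^2/v^2$.
\end{lem}

\begin{proof}
Let $\hat Y\subset G$ be the union of the labels in $Y$, so that $|\hat Y|\geq(1-\eta)v$. Let $U$ be the set of the proper vectors $u$ whose copy lies in $Y$. For a real function $\psi$ on $\hat Y$, denote its mean by $\bar\psi$ and its maximum norm by $\|\psi\|$. Put $\omega_\psi(u)=\sum_j\psi(L_j(u))$ for $u\in U$, and $\omega_\psi(u)=0$ otherwise. With $u$ uniform on $G^r$, define a linear operator by
$$(M\psi)(x)=\sum_{i=1}^b\mathbb{E}\bigl[\omega_\psi(u)\mid L_i(u)=x\bigr]\qquad(x\in\hat Y).$$
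Given $L_i(u)=x$, each other $L_j(u)$ is uniform on $G$, and $u\in U$ with probability $1-O(\eta)$ by Lemma \ref{random}. Hence
$$\|M\psi-M_0\psi\|=O(\eta)\|\psi\|,\qquad\text{where } M_0\psi=b\psi+b(b-1)\bar\psi.$$
The operator $M_0$ has the inverse $\varphi\mapsto\varphi/b-(b-1)\bar\varphi/b^2$, of norm less than $1$, and it sends the constant function $1$ to $b^2$. So, for small $\eta$, the equation $M\psi=b^2$ has a solution with $\|\psi-1\|=O(\eta)$.

For this $\psi$, choose $u$ with probability proportional to $\omega_\psi(u)$. The probability that its copy contains $\pm x$ is proportional to $(M\psi)(x)+(M\psi)(-x)$. So it is the same for all the labels of $Y$, and hence equals $b/|Y|$. Moreover, no vector is chosen with probability greater than $2/v^r$. The last bound now follows from Definition \ref{def:pat}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{part}]
Let $b$ be the size of $P$, let $b_0$ be the largest size of a pattern in $\Pat$, and let $C$ be as in Lemma \ref{abs2}. Choose $p>0$ so that $(C+1)p$ is sufficiently small compared with $\alpha$ and with the constants $\eta$ of Lemma \ref{abs2} and of Lemma \ref{frac} (for all the patterns in $\Pat$). Put
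$$\beta=\frac{p^{b_0}}{16b_0^2},\qquad\gamma=\frac{\beta}{4b_0^2},$$
and finally take $\eps$ sufficiently small. Let $X_0$ be obtained from $X$ by deleting the labels of the involutions. At most $\eps v+2\tau$ labels lie outside $X_0$.

We first choose a reserve. Given $x\in X$ and $Q\in\Pat$, repeated use of Lemma \ref{random} gives at least $v/(8b_0^2)$ copies of $Q$ which contain $x$, have their other labels in $X_0$, and are otherwise pairwise disjoint. Put each label of $X_0$ into a set $R$ independently with probability $p$. By Chernoff's inequality and a union bound, we can fix $R$ so that $|R|\leq pv$ and
\begin{itemize}
\item[(R)] for all $x\in X$ and $Q\in\Pat$, there are at least $\beta v$ copies of $Q$ which contain $x$, have their other labels in $R$, and are otherwise pairwise disjoint.
\end{itemize}
In particular $|R|\geq\beta v$. Take $A\subseteq X_0\setminus R$ as in Lemma \ref{abs2}, and put $Y=X_0\setminus(A\cup R)$.

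Next we cover most of $Y$. Since $|X\setminus Y|\leq(C+1)pv+\tau\leq\alpha v$, we can delete from $[1,N]$ some indices $i$ with $P_i=P$, to obtain a set $I$ for which the sizes of the $P_i$, $i\in I$, add up to a number in $[|Y|-b+1,|Y|]$. Consider the hypergraph on the disjoint union of $I$ and $Y$ whose edges are the sets $\{i\}\cup B$, where $B\subseteq Y$ is a copy of $P_i$. Give this edge the probability of $B$ in Lemma \ref{frac}. Each $i\in I$ has total weight $1$, each label has total weight at most $1$, and each pair of vertices has total weight $O(1/v)$. By Theorem \ref{kahn}, we find disjoint copies of $P_i$ in $Y$ for all but at most $\gamma v$ indices $i\in I$. They cover all but at most $b_0\gamma v+b+\tau$ labels of $X\setminus(A\cup R)$.

Cover each of these remaining labels by a copy of $P$ whose other labels are unused labels of $R$. Then, for each index $i\in I$ still without a copy, choose an unused label of $R$ and a copy of $P_i$ through it, made of unused labels of $R$. By (R) all these choices are possible, since in total they use at most
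$$b_0\,(b_0\gamma v+b+\tau+\gamma v)<\beta v$$
labels of $R$.

We have now chosen a copy of $P_i$ for every $i$ with $P_i\neq P$, and some copies of $P$. The uncovered part of $X$ is $A\cup R'$ for some $R'\subseteq R$. Its size is divisible by $b$, and if $P$ is even then $\sigma(A\cup R')=\sigma(X)=0$. So it is $P$-tileable, by the choice of $A$. Since the sizes of $P_1,\ldots,P_N$ add up to $|X|$, the total number of copies of $P$ is the required one.
\end{proof}

Multiplicities are dealt with by enlarging the group.

\begin{cor}\label{fold}
Let $\Pat$, $P$ and $\alpha$ be as in Theorem \ref{part}. There is an integer $\ell_0$, independent of $\lambda$, with the following property. Let $J$ have index at least $\ell_0$ in $G$, and let $\Lambda$ be a half-list. Let $P_1,\ldots,P_N\in\Pat$ have sizes adding up to $|\Lambda|$, with $P_i=P$ for at least $\alpha\lambda v$ indices $i$. If $P$ is even, suppose also that every $P_i$ is even and that the sum of $\Lambda$ lies in $2G$. Then there are vectors $u_1,\ldots,u_N$ over $G$ such that the lists $P_1(u_1),\ldots,P_N(u_N)$ together form a half-list. If $\lambda=1$, the vectors can be taken proper.
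\end{cor}

\begin{proof}
For $\lambda=1$, apply Theorem \ref{part} to the set of the labels in $G\setminus J$. Assume $\lambda\geq2$, and change signs so that the terms of $\Lambda$ with the same label are equal. By Lemma \ref{random}, there is a copy of $P_1$ avoiding $J$ and $G[2]$. Delete one occurrence of each of its labels from $\Lambda$.

We lift the remaining terms to $G^*=G\times\Z_\lambda$. Give distinct second coordinates to the occurrences of each element; for an involution, which occurs $\lambda/2$ times, use $1,\ldots,\lambda/2$. The lifted terms have distinct labels in $G^*$. Some element which is not an involution occurs exactly $\lambda-1$ times. By choosing the coordinate that it omits, we can make the sum of all the second coordinates zero.

We obtain a set $X$ of at least $(1-1/\ell_0)|G^*|/2-O(1)$ labels of $G^*$, with $\sigma(X)=0$ if $P$ is even. Also $|G^*[2]|\leq2\tau$. For large $\ell_0$, Theorem \ref{part} applies to $G^*$, $X$ and $P_2,\ldots,P_N$, with $\alpha/2$ and $2\tau$ in place of $\alpha$ and $\tau$. Now project the resulting vectors to $G$.
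\end{proof}

\section{Heffter arrays when the index is large}\label{sec:H}

We identify the set of filled cells of an array with a bipartite graph, whose vertices are the rows and the columns. A \emph{flow} on a bipartite graph $B$ is an assignment of group elements to the edges which has sum zero at every vertex. The values on the edges outside a spanning tree can be prescribed freely, and they determine all the others as integer linear forms. Let $L_e$ be the form of the edge $e$. As guards, take the forms $\sum_{e\in I}L_e$, where $I$ is a set of edges at a vertex $z$ and $2\leq|I|\leq\deg z-2$. Call this system $P_B$.

\begin{lem}\label{flow}
If $B$ is a $3$-connected bipartite graph, then $P_B$ is an even pattern.
\end{lem}

\begin{proof}
If deleting some edges leaves $B$ connected, they lie outside a spanning tree, and so their forms are independent. This applies to any two edges. Three edges whose deletion disconnects $B$ form an edge cut, which gives a relation with coefficients $\pm1$.

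Consider a guard defined by $I$ and $z$, and an edge $e$. Choose two edges at $z$ other than $e$, one in $I$ and one outside $I$. Since $B-z-e$ is connected, they lie on a cycle avoiding $e$. On the flow with alternating values $\pm1$ along this cycle, the guard is $\pm1$ and $L_e$ is $0$. As $L_e$ takes the value $1$ on some integer flow, the two forms are independent. Finally, $\sum_eL_e=0$.
\end{proof}

The flows on $K_{a,b}$ are the $a\times b$ arrays with zero row and column sums. They can be modified in the following way.

\begin{ex}
The two flows
$$\begin{array}{|c|c|c|}\hline
1&2&-3\\\hline
4&-20&16\\\hline
-5&18&-13\\\hline
\end{array}\qquad\text{and}\qquad
\begin{array}{|c|c|c|}\hline
7&-4&-3\\\hline
-2&-14&16\\\hline
-5&18&-13\\\hline
\end{array}$$
have the same entries up to sign, except that $1$ and $20$ are replaced by $7$ and $14$.
\end{ex}

\begin{lem}\label{switchK}
If $a,b\geq3$, the pattern of $K_{a,b}$ is switchable.
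\end{lem}

\begin{proof}
Let $x,y,x',y',Z$ be as in Definition \ref{def:sw}. Choose $z\in G$ uniformly, and put $z^*=x+y-z$. Given $z$, choose a flow $M$ uniformly subject to
$$M_{11}=x,\qquad M_{22}=-y,\qquad M_{12}+M_{21}=z-x.$$
Without conditioning on $z$, the flow $M$ is uniform subject to the first two equations. Let $\tilde M$ be the flow obtained by adding $z-x$ in the cells $(1,1),(2,2)$ and subtracting it in $(1,2),(2,1)$. Its upper left corner is
$$\begin{array}{|c|c|}\hline z&-M_{21}\\\hline -M_{12}&-z^*\\\hline\end{array}\;.$$
Define $M'$ and $\tilde M'$ in the same way from $x',y'$, using the same $z$ but otherwise independently.

Call the cells $(1,1),(2,2)$ \emph{fixed} and the others \emph{free}. Let $W$ be the list consisting of $z$, $z^*$ and the free entries of $M$ and $M'$. Up to signs, $W$ together with $x,y$ lists the entries of $M$ and $\tilde M'$, while $W$ together with $x',y'$ lists those of $\tilde M$ and $M'$. So it suffices to show that, with probability $1-O(\eta)$, the terms of $W$ have distinct labels outside $Z\cup\{\pm x,\pm y,\pm x',\pm y'\}$, and no guard vanishes on any of the four flows.

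We first show that all the terms of $W$ and all the guards are uniformly distributed. Let $H$ be an integer flow which is zero on the fixed cells. Adding to $M$ the product of $H$ with a uniformly random element of $G$ does not change the distribution of $M$. If $H_{12}+H_{21}=0$, it does not change the distribution given $z$ either. For $i,j\geq3$, this applies to the hexagon with values
$$+1\ \text{ in } (1,2),(2,j),(i,1),\qquad -1\ \text{ in } (2,1),(1,j),(i,2).$$
Hence, given $z$, every free entry in the first two rows or columns is uniform. So is every guard of these four lines, on $M$ and therefore on $\tilde M$. For instance, for a guard of the first row we may assume, passing to the complementary set, that it involves column $2$; then we choose a column $j\geq3$ that it does not involve.

If $(a,b)\neq(3,3)$, each remaining cell lies on a $4$-cycle avoiding the upper left corner, so its entry is also uniform given $z$. If $a=b=3$, the only remaining entry is $M_{33}=z-y$, which is uniform but determined by $z$. A guard of any other line has the same value on $M$ and $\tilde M$. It is uniform because any two cells of that line lie on a $4$-cycle or a hexagon avoiding the fixed cells. The same statements hold for $M'$ and $\tilde M'$.

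It remains to show that two terms of $W$ agree up to sign with probability $O(1/v)$. Consider two free cells $e,f$ of $M$, and let $B'$ be $K_{a,b}$ without the two fixed edges. By the above, $B'$ has no bridge. If some cycle of $B'$ contains exactly one of $e,f$, then $M_e+M_f$ and $M_e-M_f$ are uniform. Otherwise $\{e,f\}$ is an edge cut of $B'$, and together with one or both fixed edges it is an edge cut of $K_{a,b}$. Then one of $M_e+M_f$ and $M_e-M_f$ is a constant of the form $\pm x$, $\pm y$ or $\pm x\pm y$, which is nonzero, and the other is $2M_e$ plus a constant. The same argument applies inside $M'$.

Any other two terms of $W$ are independent given $z$. So we are done if one of them is uniform given $z$. This leaves the pairs among $z$, $x+y-z$ and, when $a=b=3$, $z-y$ and $z-y'$. For each such pair, one of the sum and the difference is $\pm2z$ plus a constant. The other is, up to sign, one of the nonzero elements $x+y$, $x$, $y$, $x'$, $y'$, $y-y'$.
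\end{proof}

We now need a set of filled cells that splits into small pieces. For $1\leq d\leq c$, let $C(c,d)$ be the graph of a $c\times c$ array with $d$ cyclically consecutive filled diagonals. If $d\geq3$ it is $3$-connected, since it contains the prism or M\"obius ladder $C(c,3)$ as a spanning subgraph.

\begin{lem}\label{square}
Let $3\leq d\leq c$. There is a $d$-regular bipartite graph $D(c,d)$, with two parts of size $c$, which is an edge-disjoint union of complete bipartite graphs with both parts of size at least $3$, and of at most $d$ graphs $C(c',d')$ with $3\leq d'\leq c'\leq20$.
\end{lem}

\begin{proof}
We use induction on $c$. If $c\leq20$, take $C(c,d)$. Assume $c\geq21$ and put $g=c-d$. We describe $D(c,d)$ by blocks, with square blocks on the diagonal; $K$ denotes a completely filled block and $\varnothing$ an empty one. If $g\geq d$, if $g\leq2$, or if $3\leq g\leq d-3$, take respectively
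$$\begin{array}{|c|c|}\hline K_{d,d}&\varnothing\\\hline \varnothing&D(g,d)\\\hline\end{array}\;,\qquad
\begin{array}{|c|c|}\hline C(5,5-g)&K\\\hline K&D(c-5,d-5)\\\hline\end{array}\;,\qquad
\begin{array}{|c|c|}\hline \varnothing&K\\\hline K&D(d,d-g)\\\hline\end{array}\;,$$
where the empty block in the last array has size $g\times g$.

In the remaining cases $g\in\{d-2,d-1\}$. Put $w=d-3$, so that $c=2w+\rho$ with $\rho\in\{4,5\}$. Since $c\geq21$, we have $w-\rho\geq3$. Take
$$\begin{array}{|c|c|c|}\hline
K_{w,w}&D(w,3)&\varnothing\\\hline
D(w,3)&D(w,w-\rho)&K\\\hline
\varnothing&K&C(\rho,3)\\\hline
\end{array}\;.$$
Each line has $w+3=d$ filled cells, and the number of pieces $C(c',d')$ is at most $3+3+(w-\rho)+1\leq d$.
\end{proof}

\begin{lem}\label{skeleton}
Let $h\geq3$. Suppose that $3\leq s\leq n$, $3\leq k\leq m$, $ms=nk$, and that $nk$ is large in terms of $h$. Then there is a set of cells of an $m\times n$ array, with $s$ cells in each row and $k$ in each column, which can be partitioned into pieces so that
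\begin{itemize}
\item[(1)] each piece is a $3$-connected bipartite graph with at most $8h+40$ vertices;
\item[(2)] at least half of the cells lie in complete bipartite pieces;
\item[(3)] if a row or a column has fewer than $h$ of the cells, they all lie in one piece.
\end{itemize}
\end{lem}

\begin{proof}
By transposing, we may assume $s\leq k$. As in the reduction theorem of \cite{MP3}, put $d=\gcd(s,k)$, $s=d\bar s$ and $k=d\bar k$; then $m=\bar kc$ and $n=\bar sc$ for some $c\geq d$. Take any $d$-regular bipartite graph with parts of size $c$, and replace each row by $\bar k$ copies and each column by $\bar s$ copies. This \emph{blow-up} has the required numbers of cells in each line. We will use that every integer greater than $2$ is a sum of terms from $\{3,4,5\}$.

Suppose first that $k<2h$. Blow up a disjoint union of copies of $K_{d,d}$ and one graph $C(c',d)$ with $d\leq c'<2d$, and take the components as pieces. All of them but one are $K_{k,s}$. The last has fewer than $8h$ vertices. It is $3$-connected, being $K_{k,s}$, or a blow-up of a $3$-connected graph, or (if $d=2$ and $c'=3$) a blow-up of a hexagon with $\bar s,\bar k\geq2$.

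Next, suppose that $k\geq2h$ and $\bar k\geq3$. The blow-up of $C(c,d)$ is an edge-disjoint union of $c$ graphs $K_{\bar k,s}$, one for each row of $C(c,d)$. Split the $\bar k$ rows of each of them into groups of size $3$, $4$ or $5$. If $s\geq h$, split its $s$ columns in the same way.

Finally, suppose that $k\geq2h$ and $\bar k\leq2$. Then $\bar s=1$ and $s=d\geq h$, so (3) is vacuous. The blow-up of $D(c,d)$ is an edge-disjoint union of $\bar k$ copies of $D(c,d)$. Decompose them as in Lemma \ref{square}, and split each complete bipartite graph into graphs $K_{a,b}$ with $a,b\in\{3,4,5\}$. In each copy, at most $400d$ of the $cd$ cells lie in other pieces. As $nk\leq2c^2$, the number $c$ is large, and (2) follows.
\end{proof}

The next result is needed only for the last sentence of Theorem \ref{main}.

\begin{thm}[Kuang and Wang \cite{KW}; Nguyen, Tran and Vu \cite{NTV}]\label{order}
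There is an absolute constant $h$ such that every set of at least $h$ nonzero elements of a finite abelian group has an ordering whose nonempty partial sums are pairwise distinct.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
We have already seen that \eqref{parity} is necessary, so assume that it holds. Take $h\geq3$ as in Theorem \ref{order}. Since $nk\geq(\ell_0-1)/2$, Lemma \ref{skeleton} applies when $\ell_0$ is large. By Lemma \ref{flow}, the pieces give even patterns, which belong to a fixed finite set $\Pat$. As $nk\geq\lambda v/4$, some complete bipartite piece occurs at least $\alpha\lambda v$ times, where $\alpha>0$ is an absolute constant. Its pattern is switchable by Lemma \ref{switchK}.

Corollary \ref{fold} now gives a flow on each piece, such that all their values together form a half-list. Write these values in the corresponding cells. In each row or column, the entries belonging to any one piece have sum zero. Hence we obtain the required Heffter array.

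Let $\lambda=1$, so that the flows come from proper vectors. A line with at least $h$ entries can be ordered by Theorem \ref{order}. A shorter line lies in a single piece. Its entries are nonzero and have sum zero, and the guards do not vanish, so no nonempty proper subset of the line has sum zero. Every ordering of such a line has distinct partial sums.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cyc}]
If $\Z_v\setminus J$ contains an involution, then $v-t$ is odd, and so $\lambda$ is even by \eqref{count}. Thus a half-list always exists. If $v$ is odd, then $2G=G$. If $v$ is even, \eqref{parity} says that a half-list has an even number of odd terms. This number is $\lambda v/4$ when $\ell$ is even, and $\lambda(v-t)/4=nk/2$ when $\ell$ is odd. Apply Theorem \ref{main} with $\tau=2$.
\end{proof}

\section{Difference families and cyclic designs}\label{sec:df}

Let $F$ be a graph with $e\geq3$ edges and no isolated vertices. Take a variable $u_i$ for each vertex $i$, a form $u_i-u_j$ for each edge $ij$ (in either orientation), and a guard $u_i-u_j$ for each pair of non-adjacent vertices. The forms of the edges of any forest are independent, and those of a triangle satisfy a relation with coefficients $\pm1$. So we obtain a pattern $Q_F$, which is even exactly when all the degrees of $F$ are even. A proper vector places the vertices of $F$ at distinct elements of $G$.

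To construct switches we use a decomposition theorem for dense graphs. A graph is \emph{$F$-divisible} if its number of edges is a multiple of $e$, and each of its degrees is a multiple of the greatest common divisor of the degrees of $F$.

\begin{thm}[Barber, K\"uhn, Lo and Osthus \cite{BKLO}]\label{dense}
There is $\delta=\delta(F)>0$ such that, for large $n$, every $F$-divisible graph with $n$ vertices and minimum degree at least $(1-\delta)n$ is an edge-disjoint union of copies of $F$.
\end{thm}

\begin{lem}\label{switchF}
The pattern $Q_F$ is switchable.
\end{lem}

\begin{proof}
Fix a large $n\equiv1\pmod{2e}$, depending only on $F$; then $K_n$ is $F$-divisible. Choose four vertices $a,b,c,d$, and delete from $K_n$ four edge-disjoint copies of $F$. They contain the edges $ac$, $ad$, $bc$, $bd$ respectively, and their other vertices are all distinct and lie outside $\{a,b,c,d\}$. Write the remaining graph as $\Gamma+ab+cd$, so that $\Gamma$ has no edge inside $\{a,b,c,d\}$. The graph $\Gamma+ab+cd$ is $F$-divisible and has minimum degree $n-O(1)$. The graph $\Gamma+ad+cb$ has the same degrees. By Theorem \ref{dense}, both can be decomposed into copies of $F$.

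Now let $x,y,x',y',Z$ be as in Definition \ref{def:sw}. Put
$$\pi(a)=x,\qquad\pi(b)=0,\qquad\pi(c)=y',\qquad\pi(d)=x-x'.$$
These four elements are distinct, and the edges $ab$, $cd$, $ad$, $cb$ have differences $x$, $y$, $x'$, $y'$. For every other vertex $i$, choose $\pi(i)\in G$ uniformly and independently.

Each edge of $\Gamma$ has a random endpoint, so its difference is uniformly distributed. Consider two edges of $\Gamma$. If some random vertex lies on exactly one of them, their differences agree up to sign with probability at most $2/v$. Otherwise they join one random vertex $i$ to two of $a,b,c,d$. Taken from $i$, the two differences are then distinct, and their sum is $2\pi(i)$ plus a constant.

So, with probability $1-O(\eta)$, the map $\pi$ is injective and the edges of $\Gamma$ have distinct labels outside $Z\cup\{\pm x,\pm y,\pm x',\pm y'\}$. Let $W$ be the set of these labels. The two decompositions show that $W\cup\{\pm x,\pm y\}$ and $W\cup\{\pm x',\pm y'\}$ are $Q_F$-tileable.
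\end{proof}

\begin{proof}[Proof of Theorem \ref{main_df}]
Choosing one orientation for each edge of a difference family gives a half-list whose length is a multiple of $e$. Its sum lies in $2G$ if all the degrees of $F$ are even. So (1)--(3) are necessary.

Conversely, apply Corollary \ref{fold} with $\Pat=\{Q_F\}$, $N=\lambda|G\setminus J|/(2e)$ and $\alpha=1/(4e)$. Each vector $u_i$ maps the vertices of $F$ to $G$, and the differences are as required. These maps are injective: if $\lambda=1$ because the vectors are proper, and if $F$ is complete because all the differences lie outside $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{steiner}]
For (2), the group has odd order. Apply Theorem \ref{main_df} with $J=\{0\}$ and $\lambda=1$, and take all the translates of the resulting graphs. With $F=K_k$, this also gives (1) for $v\equiv1\pmod{k(k-1)}$.

If $v\equiv k\pmod{k(k-1)}$, let $J$ be the subgroup of order $k$ of $\Z_v$. When $k$ is odd, so is $v$. When $k$ is even, $J$ contains the involution and the degrees of $K_k$ are odd. So there is a $(\Z_v,J,K_k,1)$-difference family. Its translates and the cosets of $J$ form a cyclic $S(2,k,v)$.

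We recall the standard argument for necessity. Suppose that a block $B$ of a cyclic $S(2,k,v)$ is fixed by some $g\neq0$, and let $x,y\in B$. The blocks $B$ and $B+(y-x)$ both contain $y$ and $y+g$, so they are equal. Hence $B$ is a coset of the subgroup of order $k$. Thus there is at most one short orbit of blocks, which accounts for $k-1$ differences, while every other orbit accounts for $k(k-1)$ differences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ooc}]
Put $N=\lfloor(v-1)/(k(k-1))\rfloor$. A code cannot use the difference $v/2$. So a code of size $N'$ is the same as a family of $N'$ disjoint copies of $Q_{K_k}$ among the labels $\pm1,\ldots,\pm\lfloor(v-1)/2\rfloor$, and hence $N'\leq N$.

Let $X$ consist of $N\binom k2$ of these labels; fewer than $\binom k2$ are omitted. By Theorem \ref{part} and Lemma \ref{switchF}, $X$ is tileable if $k$ is even or $\sigma(X)=0$. The equality $\sigma(X)=0$ is automatic for odd $v$. For even $v$ it can be arranged whenever some label is omitted.

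This leaves the case where $k$ is odd and $v=Nk(k-1)+2$. Here a code of size $N$ must use all the labels, so it exists if and only if $1+2+\dots+(v/2-1)$ is even, that is, if and only if $v\equiv0,2\pmod8$. Otherwise, the same argument with $N-1$ in place of $N$ omits some labels, and gives a code of size $N-1$.
\end{proof}

\end{document}
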